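\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\opt}{opt}

\begin{document}
\title{Constant-factor decoding of corrupted non-Gaussian one-bit measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-bit compressed sensing with independent sub-gaussian entries, no dithering, and a fraction $\beta$ of the bits flipped by an adversary. The signal need not be identifiable in this model, but the sign function it defines always is. We give a polynomial-time decoder that recovers this function from $m$ bits with error $O(\beta)+\widetilde O(s\log n/m)$, for all $s$-sparse signals in $\R^n$. Nothing is assumed about the size of the coordinates of the signal. A sparse vector can be extracted at a polylogarithmic loss. As a special case, halfspaces on the Boolean cube can be agnostically learned to error $O(\opt)+\varepsilon$ in polynomial time from $\widetilde O(n/\varepsilon)$ examples. The previous polynomial-time guarantee was $O(\opt^{1/25})+\varepsilon$.
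\end{abstract}

\maketitle

\section{Introduction}

One-bit compressed sensing \cite{BB} seeks a vector $x\in\R^n$ with at most $s$ nonzero coordinates from the bits
\[
y_i=\sign\ip{a_i,x},\qquad i=1,\dots,m,
\]
where $\sign(0)=1$. A fraction $\beta$ of these bits may be wrong. For Gaussian measurement vectors $a_i$ the problem is well understood. The best possible Euclidean error in the direction of $x$ is $s/m$, up to logarithms \cite{JLBB}. Convex programming gives robust recovery at a slower rate \cite{PV}, and iterative hard thresholding attains the error $\widetilde O(\beta+s/m)$ \cite{MM}.

Other distributions behave differently. If the entries of $a_i$ are $\pm1$, all vectors with $x_1>\sum_{j>1}|x_j|$ produce the same bits. Ai, Lapanowski, Plan and Vershynin \cite{ALPV} proved that recovery remains possible for unit vectors with no large coordinate. For symmetric sub-gaussian entries their estimator satisfies
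\begin{equation}\label{eq:alpv}
\|\widehat x-x\|_2^2\lesssim\|x\|_\infty^{1/2}+\sqrt{s\log(2n/s)/m}.
\end{equation}
Much of the later work avoids the first term by changing the measurements, adding a random dither before quantization; see \cite{DM,CY}.

We keep the measurements unchanged and ask whether an efficient decoder can recover, for \emph{every} sparse signal, what exhaustive search would recover. Allow a threshold $t\in\R$, let $\mu$ be the law of a measurement vector, and put
\[
f_{x,t}(a)=\sign(\ip{a,x}-t),\qquad d(f,g)=\mu\{f\ne g\}.
\]
For Gaussian $\mu$ and $t=0$, the distance $d$ is the normalized angle. In general, two signals are at distance zero exactly when no number of measurements can separate them. By Vapnik--Chervonenkis theory, the sparse halfspace that contradicts the fewest bits is within distance $O(\beta+s\log(mn)/m)$ of the truth. The difficulty is to reach this accuracy in polynomial time.

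Even without sparsity this is a basic problem of learning theory, that of learning a halfspace with adversarial label noise. There $\beta$ is called $\opt$. Polynomial-time algorithms with error $O(\opt)+\varepsilon$ are known for homogeneous halfspaces under isotropic log-concave laws \cite{ABL}, for general halfspaces under the Gaussian law \cite{DKS}, and very recently for general halfspaces under log-concave laws \cite{Zheng}; see also \cite{DKM}, and \cite{Zhang} for sparse halfspaces. These results use the fact that thin slabs have small probability, which fails for discrete laws. On the cube $\{-1,1\}^n$, polynomial regression reaches $\opt+\varepsilon$ in time $n^{\poly(1/\varepsilon)}$ \cite{KKMS}. The first fully polynomial algorithm is due to Chandrasekaran, Klivans, Stavropoulos and Vasilyan \cite{CKSV}, and its error is $O(\opt^{1/25})+\varepsilon$. This is the closest earlier result, and the best that we know of.

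\subsection{Main results}

Throughout, $m,n\ge3$ and the vectors $a_1,\dots,a_m$ are independent with law $\mu$. The coordinates of $a\sim\mu$ are independent, and each coordinate $X$ satisfies
\begin{equation}\label{eq:law}
\E X=0,\qquad \E X^2\ge1,\qquad (\E|X|^p)^{1/p}\le\kappa\sqrt p\quad(p\ge1).
\end{equation}
They need not be symmetric or identically distributed. In order to speak of running time, we assume that they take values in the grid $\Gamma=2^{-B}\mathbb Z\cap[-2^B,2^B]$. The precision $B$ is arbitrary and affects only the running time. The decoder knows the ensemble, in the sense that it can draw further vectors from $\mu$. It receives no bits for them. The constants $C,c>0$ and the exponents in running times depend only on $\kappa$.

The observed vector $y\in\{-1,1\}^m$ is subject only to
\begin{equation}\label{eq:model}
\#\{i:\ y_i\ne f_{x,t}(a_i)\}\le\beta m.
\end{equation}
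We write
\[
\delta=\frac{s\log(mn)\log^8m}{m}.
\]

\begin{theorem}[Decoding with adversarial bit flips]\label{thm:main}
There is a randomized algorithm with running time $\poly(m,n,B)$ for which the following holds with probability at least $1-1/m$ over $a_1,\dots,a_m$. Let $x$ be any $s$-sparse vector, and let $t$, $\beta$, $y$ satisfy \eqref{eq:model}. Given $s$ and the pairs $(a_i,y_i)$, the algorithm returns, with probability at least $1-1/m$, a function $H:\R^n\to\{-1,1\}$ with
\[
d(H,f_{x,t})\le C(\beta+\delta).
\]
The function $H$ is computed by a branching program with at most $C\log^2m$ halfspace tests, and it depends on at most $Cs\log^3m$ coordinates.
\end{theorem}

Thus the guarantee of exhaustive search is matched up to a constant in the noise term and up to logarithms in the sampling term. The signal and the flips may be chosen after the measurement vectors, and $\beta$ need not be known. The proof is given in Section~\ref{sec:main}.

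\begin{corollary}[Agnostic learning]\label{cor:agn}
Let $(a,y)$ have any joint law with $a\sim\mu$, for example with $a$ uniform on $\{-1,1\}^n$. Let $\opt$ be the least value of $P(y\ne f_{x,t}(a))$ over $s$-sparse $x$ and $t\in\R$. From $\widetilde O(s\log n/\varepsilon)$ independent examples one can compute, in time $\poly(n,B,1/\varepsilon)$ and with probability at least $0.99$, a function $H$ with
\[
P(y\ne H(a))\le C\opt+\varepsilon .
\]
\end{corollary}

Indeed, by Bernstein's inequality the best halfspace satisfies \eqref{eq:model} with $\beta=2\opt+C\log m/m$, with probability at least $1-1/m$. The case $s=n$ covers all halfspaces. One should not expect $C=1$, since on the cube this would give a subexponential algorithm for learning parities with noise \cite{KKMS}.

The function $H$ need not be a halfspace. The next theorem produces one.

\begin{theorem}[Estimating the signal]\label{thm:proper}
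In the setting of Theorem~\ref{thm:main}, suppose that $\beta$ is given and $\eta:=\beta+\delta\le1$. In time $\poly(m,n,B)$ and with probability at least $1-2/m$, one can compute a threshold $\widehat t$ and a unit vector $\widehat x$ with at most $Cs\log^3m$ nonzero coordinates such that
\[
d(f_{\widehat x,\widehat t},f_{x,t})\le C\eta\log^4(e/\eta).
\]
\end{theorem}

To compare this with \eqref{eq:alpv}, let $\|x\|_2=1$. Let $\omega(u)$ be the supremum of $\|x'-x\|_2$ over the unit vectors $x'$ of the sparsity above that satisfy $d(f_{x',t'},f_{x,t})\le u$ for some $t'$. The theorem gives
\[
\|\widehat x-x\|_2\le\omega\big(C\eta\log^4(e/\eta)\big).
\]
On the other hand, two halfspaces at distance at most $\beta/2$ admit the same corrupted data with probability at least $1-e^{-c\beta m}$. So no decoder for this class of signals can guarantee an error below $\omega(\beta/2)/2$. The term $\|x\|_\infty^{1/2}$ is thereby replaced by the actual ambiguity of the signal.

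Our last result allows the adversary to alter the measurement vectors too. This is the contamination model of \cite{CKSV}, where the error obtained is a small power of $\beta$.

\begin{theorem}[Decoding with corrupted measurement vectors]\label{thm:nasty}
For $s=n$, Theorem~\ref{thm:main} remains true if the data arise from the pairs $(a_i,f_{x,t}(a_i))$ by replacing any $\beta m$ of them with arbitrary elements of $\Gamma^n\times\{-1,1\}$.
\end{theorem}

The proof is in the appendix.

\section{General proof structure}

The decoder repeatedly splits a region $E\subseteq\R^n$ by a halfspace that separates the positive from the negative bits in $E$ with constant advantage. We show that it can do so until a constant fraction of the minority bits in $E$ can be attributed to the adversary. This is the source of the constant factor.

On $E$, a linear form may be far smaller than its norm suggests. We prove that if $\mu(E)\ge e^{-k}$, all such forms are close to a single subspace of dimension $O(k)$, and that this subspace can be computed. For $k\approx\log m$ it can then be searched exhaustively in polynomial time.

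We fix some conventions. The \emph{slope} of an affine function $F(a)=\ip{a,x}-t$ is $x$. We call $F$ \emph{reduced} if $|F|\ge1$ on $\Gamma^n$ and $\|(x,t)\|_2\le\Lambda$. Here $\Lambda=2^{\poly(n,B)}$ is chosen so that every halfspace $f$ agrees on $\Gamma^n$ with the sign of a reduced function of the same coordinates. This is possible by Cramer's rule: after a small shift of the threshold, the system $f(a)F(a)\ge1$, $a\in\Gamma^n$, is seen to be feasible.

For a subspace $V$, let $\mathcal G(V)$ be the set of affine functions with slope in $V$ and all coefficients in $[-\Lambda,\Lambda]$. A reduced function $F$ with slope $x$ decomposes as
\begin{equation}\label{eq:dec}
F/\sigma=G+\ip{\cdot,w},\qquad \sigma=\sigma(F,V):=\max\{1,\dist(x,V)\},
\end{equation}
where $G\in\mathcal G(V)$, $w\perp V$ and $\|w\|_2\le1$. We write $[u]_R$ for the point of $[-R,R]$ nearest to $u$. Convex programs and eigenvector problems are solved to accuracy $2^{-\poly(m,n,B)}$ \cite{GLS}. The inequalities in which they are used have slack, and we suppress these errors.

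\begin{proposition}[Small ball estimate]\label{prop:sb}
Let $k\ge1$, $\mu(E)\ge e^{-k}$ and $\pi=\mu(\,\cdot\mid E)$. From samples of $\pi$ one can compute, in time $\poly(n,B,e^k,1/\theta)$ and with probability at least $1-\theta$, a subspace $V$ of dimension at most $Ck$ such that
\begin{equation}\label{eq:sb}
\pi\{|F|\ge c_0\,\sigma(F,V)\}\ge c_0\quad\text{for every reduced }F,
\end{equation}
and $\E_\pi\ip{a,w}^2\le C\|w\|_2^2$ for every $w\perp V$. Here $c_0\in(0,1)$ depends only on $\kappa$.
\end{proposition}

The proof is given in Section~\ref{sec:sb}. Both properties persist when $V$ is enlarged. The bound on the dimension is in the spirit of Chang's lemma \cite{Chang}.

The exhaustive search takes the following form.

\begin{lemma}[Searching a subspace]\label{lem:list}
Fix constants $R\ge1>\tau>0$. Given a subspace $V$ and a probability measure $\nu$ on a list of points of $\Gamma^n$, one can compute a list $\mathcal L\subseteq\mathcal G(V)$ such that
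\[
\min_{G'\in\mathcal L}\E_\nu\big|[G]_R-[G']_R\big|\le\tau\quad\text{for all }G\in\mathcal G(V).
\]
The failure probability is $\theta$, and the time is polynomial in $e^{\dim V}$, $\log(1/\theta)$ and the input size.
\end{lemma}

\begin{proof}
The sets $\{|[G]_R-[G']_R|>\tau/2\}$ with $G,G'\in\mathcal G(V)$ are Boolean combinations of a bounded number of halfspaces with normals in $V$. Their VC dimension is therefore $O(\dim V+1)$. By the $\varepsilon$-net theorem \cite{HW}, with probability at least $1/2$ a sample of $C_{R,\tau}(\dim V+1)$ points from $\nu$ meets every such set of measure at least $\tau/4R$.

Cover $\R$ by $O(R/\tau)$ closed intervals, two of them unbounded, on each of which $[\,\cdot\,]_R$ varies by at most $\tau/2$. For every assignment of intervals to the sample points, use linear programming to find a $G'\in\mathcal G(V)$ with values in the assigned intervals, if one exists. For the assignment realized by $G$, the set above contains no sample point. Hence the expectation is at most $\tau/2+2R\cdot\tau/4R$. Repeat, and merge the lists, to reduce the failure probability.
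\end{proof}

We need two properties of the measurement vectors. Put $\ell=\lceil\log m\rceil$, let $\ell\le J\le s_1$ be integers, and put $\Delta=Js_1\log(mn)$. A \emph{program} is a rooted directed acyclic graph with two sinks, labeled $\pm1$. Every other node tests membership in a halfspace with $s_1$-sparse normal and has an outgoing edge for each answer. A program accepts the points that it routes to $+1$.

\begin{lemma}[Uniform estimates]\label{lem:unif}
With probability at least $1-1/m$ the following hold, with constants independent of $J$ and $s_1$.
\begin{enumerate}
\item[(a)] For every set $S$ accepted by a program with at most $J+3$ tests and every $u\in(0,1]$,
\[
\big|\#\{i:a_i\in S\}-m\mu(S)\big|\le u\,m\mu(S)+C\Delta/u .
\]
\item[(b)] For every $I\subseteq[m]$ with $|I|\ge\Delta$, and all orthonormal vectors $v_1,\dots,v_r$ with $r\le\ell$ that are supported on a common set of at most $s_1$ coordinates,
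\[
\frac1{|I|}\sum_{i\in I}\sum_{j\le r}\ip{a_i,v_j}^2\le C_0\ell .
\]
\end{enumerate}
\end{lemma}

The proof is standard and appears in the appendix.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We use the parameters
\[
J=C_1\ell^2,\qquad s_1=C_2Js\ell,\qquad m_0=C_3\ell\Delta
\]
and two small constants $\gamma,\rho>0$. They are chosen in the order $\gamma,\rho,C_1,C_2,C_3$, and the constants written $C$ in Sections~\ref{sec:screen} and~\ref{sec:sep} do not depend on them. We work on the event of Lemma~\ref{lem:unif}. Fix $x,t,y$, and let $F$ be a reduced function with $s$-sparse slope that represents $f_{x,t}$.

For $E\subseteq\R^n$ let $I_\pm=\{i:a_i\in E,\ y_i=\pm1\}$ and $m_\pm=|I_\pm|$. Let $\nu_\pm$ be the empirical measure of $(a_i)_{i\in I_\pm}$, and let $b(E)$ be the number of flipped bits with $a_i\in E$.

\begin{proposition}[Splitting]\label{prop:split}
Let $E$ be accepted by a program with at most $J$ tests that reads only the coordinates in $T$, where $|T|\le s_1-C_2s\ell$. Assume that $\min(m_+,m_-)\ge m_0$. A polynomial-time procedure returns a set $T'\supseteq T$ with $|T'\setminus T|\le C_2s\ell$ and a halfspace $h$ in the coordinates $T'$. If $b(E)\le\rho\min(m_+,m_-)$, then with probability at least $1-1/(Jm)$,
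\begin{equation}\label{eq:adv}
|\nu_+(h)-\nu_-(h)|\ge\gamma .
\end{equation}
\end{proposition}

We first deduce the theorem, using the boosting scheme of Mansour and McAllester \cite{MMc}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We build a program in layers, starting from the region $\R^n$ and from $T=\emptyset$. Consider a region $E$ in the current layer. If $\min(m_+,m_-)<m_0$, we \emph{stop} at $E$. Otherwise we run the procedure of Proposition~\ref{prop:split}, replace $T$ by $T'$, and check \eqref{eq:adv}. If it fails we stop at $E$. If it holds we cut $E$ into $E\cap h$ and $E\setminus h$.

Once the layer has been processed, we stop at all pieces with $m_+m_-=0$. The other pieces are merged according to the value of $\lfloor2\gamma^{-2}\log(m_+/m_-)\rfloor$. This gives the next layer, which has at most $C\ell/\gamma^2$ regions. The stopped sets will partition $\R^n$, and on each of them we let $H$ be the majority bit.

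Let $\Phi$ be the sum of $\sqrt{m_+m_-}$ over a layer. Cutting a region multiplies its contribution by
\[
\sqrt{\nu_+(h)\nu_-(h)}+\sqrt{\nu_+(h^c)\nu_-(h^c)}\le\sqrt{1-\gamma^2}\le e^{-\gamma^2/2}.
\]
If pieces with $m_+/m_-\in[u,ue^{\gamma^2/2}]$ are merged, then
\[
\Big(\sum m_+\sum m_-\Big)^{1/2}\le e^{\gamma^2/4}\sqrt u\sum m_-\le e^{\gamma^2/4}\sum\sqrt{m_+m_-}.
\]
So $\Phi$ shrinks by the factor $e^{-\gamma^2/4}$ from each layer to the next. Initially $\Phi\le m$, and every later nonempty layer has $\Phi\ge1$. Hence there are at most $1+4\ell/\gamma^2$ layers, and at most $J$ regions in all if $C_1$ is large. In particular, the hypotheses of Proposition~\ref{prop:split} on the program and on $T$ always hold.

With probability at least $1-1/m$, every call with $b(E)\le\rho\min(m_+,m_-)$ succeeds. Then each stopped region has $\min(m_+,m_-)\le m_0+b(E)/\rho$. The stopped regions are disjoint, so
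\[
\#\{i:H(a_i)\ne f_{x,t}(a_i)\}\le Jm_0+\beta m/\rho+\beta m .
\]
The set $\{H\ne f_{x,t}\}$ is accepted by a program with $J+2$ tests. Lemma~\ref{lem:unif}(a) with $u=1/2$ gives $d(H,f_{x,t})\le C(\beta+Jm_0/m)$. Finally, $Jm_0\le Cs\ell^8\log(mn)$.
\end{proof}

\subsection{Splitting: selecting coordinates}\label{sec:screen}

We turn to Proposition~\ref{prop:split}. Replacing $(y,F)$ by $(-y,-F)$ if necessary, assume that $m_+\le m_-$. We obtain $T'$ by adding to $T$ every coordinate $j$ for which
\begin{equation}\label{eq:select}
|\E_{\nu_+}\ip{a,e_j}|>\rho/\sqrt s\qquad\text{or}\qquad\E_{\nu_+}\ip{a,e_j}^2>C_0 .
\end{equation}
By Lemma~\ref{lem:unif}(b), fewer than $\ell$ coordinates satisfy the second condition. By the same lemma with $r=1$, the mean of $\nu_+$ has squared norm at most $C_0\ell$ on any $s_1$ coordinates. So at most $C_0s\ell/\rho^2$ coordinates satisfy the first condition, and we take $C_2=\lceil1+C_0/\rho^2\rceil$.

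From now on assume that $b(E)\le\rho m_+$. Put $\pi=\mu(\,\cdot\mid E)$, $E_\pm=E\cap\{\pm F>0\}$ and $\mu_\pm=\mu(\,\cdot\mid E_\pm)$. Let $S$ be $\R^n$, or a halfspace or slab with $s_1$-sparse normal. The number of $i$ with $a_i\in E_\pm\cap S$ differs from $m_\pm\nu_\pm(S)$ by at most $b(E)$. So Lemma~\ref{lem:unif}(a) with $u=\rho$ gives, for $C_3\ge C/\rho^2$,
\begin{equation}\label{eq:compare}
|m\mu(E_\pm)-m_\pm|\le C\rho m_\pm,\qquad|\nu_\pm(S)-\mu_\pm(S)|\le C\rho .
\end{equation}
In particular $q:=\pi(E_+)$ lies in $(0,2/3]$.

The set $T'$ may miss much of the support of $x$. We show that it nevertheless suffices to separate $E_+$ from $E_-$.

\begin{lemma}\label{lem:screen}
There is a halfspace $W$ in the coordinates $T'$ with $\mu_+(W^c)+\mu_-(W)\le C\rho^{1/4}$.
\end{lemma}

\begin{proof}
Write $F=U+\xi$, where $U$ is an affine function of the coordinates $T'$ and $\xi=\ip{a,z}$ with $z$ supported outside $T'$. Under $\mu$, the variable $\xi$ is independent of $(U,\one_E)$. We may assume that $z\ne0$. List its nonzero entries as $|z_1|\ge|z_2|\ge\cdots$, padded with zeros.

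\emph{Step 1: the scale of $\xi$.} By \eqref{eq:law} and H\"older's inequality, $\E\ip{a,v}_+=\frac12\E|\ip{a,v}|\ge c\|v\|_2$. The Paley--Zygmund inequality gives $c_1\in(0,1/2)$ such that
\begin{equation}\label{eq:pz}
\mu\{\ip{a,v}\ge c_1\|v\|_2\}\ge c_1\quad\text{for all }v .
\end{equation}
Following Montgomery-Smith \cite{MS}, put
\[
r=\max\Big\{1,\Big\lfloor\frac{\log(1/q)}{2\log(1/c_1)}\Big\rfloor\Big\},\qquad K=\sum_{j\le r}|z_j|+\sqrt r\Big(\sum_{j>r}z_j^2\Big)^{1/2}.
\]
Then $\|z\|_2\le K\le2\sqrt r\|z\|_2$. For $i\le r$, the block $(z_i,z_{i+r},z_{i+2r},\dots)$ has norm at least $|z_i|$ and at least $(r^{-1}\sum_{j>r}z_j^2)^{1/2}$. The norms of the $r$ blocks thus add up to at least $K/2$. Applying \eqref{eq:pz} to each block, we get
\begin{equation}\label{eq:tail}
\mu\{\xi\ge c_1K/2\}\ge c_1^r .
\end{equation}

\emph{Step 2: $\E_{\nu_+}\xi^2\le CK^2$.} By \eqref{eq:select}, the first $r$ terms of $\xi$ have $L_2(\nu_+)$ norm at most $\sqrt{C_0}\sum_{j\le r}|z_j|$. If other terms remain, let $\zeta$ be their sum, rescaled to have unit slope. It is sub-gaussian and independent of $\one_E$. Lemma~\ref{lem:unif}(a) with $u=1$ and \eqref{eq:compare} give, for all $v>0$,
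\[
\#\{i\in I_+:|\zeta(a_i)|>v\}\le Cm_+q^{-1}e^{-cv^2}+C\Delta .
\]
By Lemma~\ref{lem:unif}(b), the $\lceil C\Delta\rceil$ largest values of $\zeta(a_i)^2$, $i\in I_+$, add up to at most $C\ell\Delta\le Cm_+$. Among the other indices the count above is at most $m_+\min\{1,Cq^{-1}e^{-cv^2}\}$. Integration yields $\E_{\nu_+}\zeta^2\le C\log(e/q)\le Cr$, which proves the claim.

\emph{Step 3: $\xi$ is nearly uncorrelated with the bits.} Let $\psi=[\xi]_{K/\sqrt\rho}$, so that $|\xi-\psi|\le\sqrt\rho\,\xi^2/K$. By \eqref{eq:select} we have $|\E_{\nu_+}\xi|\le\rho\|z\|_1/\sqrt s\le\rho K$. With Step 2, this gives $|\E_{\nu_+}\psi|\le C\sqrt\rho K$. Likewise $|\E_\mu\psi|\le C\sqrt\rho K$. Integrating \eqref{eq:compare} over the level sets of $\psi$ gives $|\E_{\nu_+}\psi-\E_{\mu_+}\psi|\le C\sqrt\rho K$.

For $u\in\R$ let $p(u)=\mu\{\xi>-u\}$, and let $g(u)$ be the covariance of $\psi$ and $\one_{\{\xi>-u\}}$ under $\mu$. By independence,
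\begin{equation}\label{eq:cov}
\E_\pi p(U)=q,\qquad\E_\pi g(U)=q\,(\E_{\mu_+}\psi-\E_\mu\psi)\le C\sqrt\rho\,Kq .
\end{equation}
If $(\xi',\psi')$ is an independent copy of $(\xi,\psi)$, then
\[
g(u)=\E(\psi-\psi')\one_{\{\xi'\le-u<\xi\}},
\]
and the integrand is nonnegative. Restrict it to $\xi'\le-c_1\|z\|_2$ when $u\le0$, and to $\xi\ge c_1\|z\|_2$ when $u>0$. By \eqref{eq:pz},
\begin{equation}\label{eq:g1}
g(u)\ge c_1^2\|z\|_2\min\{p(u),1-p(u)\}.
\end{equation}
If $p(u)<c_1^r$, then $-u\ge c_1K/2$ by \eqref{eq:tail}. Restricting to $\xi'\le0$, we obtain
\begin{equation}\label{eq:g2}
g(u)\ge\tfrac12c_1^2K\,p(u)\qquad\text{whenever }p(u)<c_1^r .
\end{equation}

\emph{Step 4: the choice of $W$.} The function $p$ is nondecreasing, so its superlevel sets define halfspaces in the coordinates $T'$.

If $q\ge\rho$, take $W=\{p(U)\ge1/2\}$. Here $K\le C\sqrt{\log(1/\rho)}\,\|z\|_2$. So \eqref{eq:cov} and \eqref{eq:g1} give
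\[
\pi(W\triangle E_+)=\E_\pi\min\{p(U),1-p(U)\}\le C\rho^{1/4}q .
\]
This suffices, because $q\le2/3$.

If $q<\rho$, take $W=\{p(U)\ge\sqrt q\}$. For $\rho\le c_1^2$ we have $c_1^r\ge\sqrt q$. So \eqref{eq:cov} and \eqref{eq:g2} give
\[
\mu_+(W^c)=q^{-1}\E_\pi\, p(U)\one_{W^c}\le C\sqrt\rho .
\]
By Markov's inequality, $\mu_-(W)\le3\pi(W)\le3\sqrt q\le3\sqrt\rho$.
\end{proof}

\subsection{Splitting: finding the halfspace}\label{sec:sep}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
We work in $\R^{T'}$. Lemma~\ref{lem:unif}(a) gives $\mu(E)\ge1/m$, whatever the value of $b(E)$. We can therefore sample $\pi$ by rejection and apply Proposition~\ref{prop:sb} with $k=\ell$. Add to the resulting subspace the vector $\E_{\nu_+}a-\E_{\nu_-}a$ and the eigenvectors of the two matrices $\E_{\nu_\pm}aa^{\mathsf T}$ with eigenvalues above $C_0$. Call the result $V$. By Lemma~\ref{lem:unif}(b), $\dim V\le C\ell$.

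Let $\nu$ be the law of a pair $(a,y)$, where $y$ is a uniform sign and $a\sim\nu_y$. Compute the list $\mathcal L$ of Lemma~\ref{lem:list} for the marginal of $a$, with $\tau=c_0^2/16$ and a constant $R\ge2$ chosen below. Among the halfspaces $h=\{G'\ge u\}$ with $G'\in\mathcal L$ and $u\in\R$, return one that maximizes $\nu_+(h)-\nu_-(h)$. This takes polynomial time because $e^{\dim V}\le m^C$.

For the analysis, let $F'$ be a reduced function representing the halfspace $W$ of Lemma~\ref{lem:screen}. Write $F'/\sigma=G+\ip{\cdot,w}$ as in \eqref{eq:dec}. Since $\pi$ is a mixture of $\mu_+$ and $\mu_-$, one of these two measures inherits the bound \eqref{eq:sb} for $F'$. By \eqref{eq:compare} and the choice of $V$,
\[
\nu\{yF'<0\}\le C\rho^{1/4},\quad\nu\{|F'|\ge c_0\sigma\}\ge c_0/4,\quad\E_\nu y\ip{a,w}=0,\quad\E_\nu\ip{a,w}^2\le C_0 .
\]
Outside an event of probability $p\le C\rho^{1/4}+4C_0/R^2$ we have $yF'>0$ and $|\ip{a,w}|\le R/2$. At such points
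\[
y\big([G]_R+\ip{a,w}\big)\ge\min\{|F'|/\sigma,\ R/2\}.
\]
Indeed, if $|G|\le R$ the left side equals $|F'|/\sigma$, and if $|G|>R$ then $G$ has the sign of $F'$. It follows that
\[
\E_\nu y[G]_R=\E_\nu y\big([G]_R+\ip{a,w}\big)\ge c_0(c_0/4-p)-Rp-\sqrt{C_0p}\ge c_0^2/8,
\]
provided $R$ is large and then $\rho$ is small. So some $G'\in\mathcal L$ has $\E_\nu y[G']_R\ge c_0^2/16$.

Now $[G']_R=\frac12\int_{-R}^R\sign(G'-u)\,du$. Hence, for some $u$, the halfspace $h=\{G'\ge u\}$ satisfies
\begin{equation}\label{eq:twogamma}
\nu_+(h)-\nu_-(h)=\E_\nu y\sign(G'-u)\ge\frac{c_0^2}{16R}=:2\gamma .
\end{equation}
This proves \eqref{eq:adv}.
\end{proof}

\section{Small ball estimate: Proof of Proposition~\ref{prop:sb}}\label{sec:sb}

We use two small constants $\tau\le\alpha$, of which $\alpha$ is chosen first. Let $\widehat\pi$ be the empirical measure of $N=\poly(n,e^k,1/\theta)$ samples of $\pi$, and let $\widehat\E$ be the corresponding average. By the Vapnik--Chervonenkis and Chebyshev inequalities, we may assume that $\widehat\pi$ and $\pi$ differ by at most $\tau/2$ on every slab, and that their second moment matrices differ by at most $1$ in norm.

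Call an affine function $F$ \emph{thin} if $\widehat\pi\{|F|>\alpha\}\le\alpha/2$. A thin function has $\pi\{|F|>\alpha\}\le\alpha$. The first lemma says that there are few independent thin functions.

\begin{lemma}\label{lem:thin}
Suppose that $F_1,\dots,F_D$ are thin, and that the slope of each is at distance at least $1$ from the span of the other slopes. Then $D<D_0:=\lceil Ck\rceil$.
\end{lemma}

\begin{proof}
By Markov's inequality, with $\pi$-probability at least $1/2$ there is a set $I\subseteq[D]$ with $|I|\ge(1-2\alpha)D$ such that $|F_j(a)|\le\alpha$ for all $j\in I$. Fix a set $I$ of this size, and let $M$ be the matrix whose rows are the corresponding slopes. It has full row rank, so $(F_j(a))_{j\in I}=M(a-a_0)$ for some fixed $a_0$.

The diagonal entries of $(MM^{\mathsf T})^{-1}$ are the inverse squared distances of each row from the span of the others. Thus its trace is at most $|I|$, and $r\ge|I|/2$ of the singular values of $M$ are at least $1/\sqrt2$. Let $P$ be the projection onto the corresponding right singular vectors. For $\alpha\le1/4$, the inequalities $|F_j(a)|\le\alpha$, $j\in I$, imply
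\[
\|P(a-a_0)\|_2\le\alpha\sqrt{2|I|}\le\sqrt r/2 .
\]
For any orthogonal projection $P$ of rank $r$ and any $a_0$, this event has $\mu$-probability at most $2e^{-cr}\le2e^{-cD/4}$, by \cite[Corollary 2.4]{RV}. If $\alpha$ is small, there are at most $(e/2\alpha)^{2\alpha D}\le e^{cD/8}$ sets $I$. Therefore $e^{-k}/2\le2e^{-cD/8}$.
\end{proof}

A thin function may have large variance, so the second moment matrix does not reveal all of them. The next lemma handles this by a convex program. It combines a barycentric transport argument, as in \cite{GRST}, with the sum-of-squares relaxation of fourth moments used in robust statistics \cite{KSS}.

\begin{lemma}\label{lem:l1l2}
With probability at least $1-\theta/3$, one can compute in time $\poly(N,B)$ a subspace $V_0$ of dimension at most $Ck$ such that
\[
c\|w\|_2\le\widehat\E|\ip{a,w}|\le\big(\widehat\E\ip{a,w}^2\big)^{1/2}\le C\|w\|_2\qquad\text{for all }w\perp V_0 .
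\]
The constants do not depend on $\tau$.
\end{lemma}

\begin{proof}
\emph{Step 1: a decomposition exists.} Let $X$ satisfy \eqref{eq:law}, and let $g_1$ be standard normal. For a large constant $L$ and all $u\ge0$,
\[
\E(\pm X-u)_+\le Ce^{-cu^2}\le L\,P(g_1\ge1+u/L)\le\E(Lg_1-u)_+ .
\]
Since the means agree, $X$ is dominated by $Lg_1$ in the convex order. By Strassen's theorem \cite{Str} there is a coupling with $X=L\,\E(g_1\mid X)$. Doing this independently in each coordinate, we couple $a\sim\mu$ with a standard Gaussian vector $g$ so that $a=L\,\E(g\mid a)$.

Condition on $a\in E$. The last identity is preserved, and the law of $g$ now has density at most $e^k$ with respect to the Gaussian measure. Talagrand's inequality \cite{Tal} bounds the squared Wasserstein distance to the Gaussian measure by twice the relative entropy. So we can extend the coupling by a standard Gaussian vector $g'$ with $\E\|g-g'\|_2^2\le2k$. Put $b(a)=L\,\E(g'\mid a)$. By Jensen's inequality,
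\begin{equation}\label{eq:transport}
\E_\pi\|a-b(a)\|_2^2\le2L^2k,\qquad\E_\pi\varphi(b(a))\le\E\varphi(Lg')\quad\text{for convex }\varphi .
\end{equation}

\emph{Step 2: a decomposition can be computed.} Let $\mathcal M$ be the set of fully symmetric tensors of order four on $\R^n$ that, as $n^2\times n^2$ matrices, are positive semidefinite with trace at most $1$. It contains $w^{\otimes4}$ for every unit vector $w$. For $M\in\mathcal M$, the polynomial $\varphi_M(b)=\ip{M,b^{\otimes4}}$ is convex: its second derivative in direction $v$ is $12(b\otimes v)^{\mathsf T}M(b\otimes v)\ge0$. Also $\E\varphi_M(g')=3\operatorname{tr}M\le3$.

Attach an unknown vector $b\in\R^n$ to each of the $N$ sample points $a$, and minimize
\begin{equation}\label{eq:program}
k^{-1}\,\widehat\E\|a-b\|_2^2+\max_{M\in\mathcal M}\widehat\E\varphi_M(b).
\end{equation}
The objective is convex, and its values and subgradients are given by a semidefinite program. So it can be minimized in polynomial time.

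The minimum is at most $C$. To see this, try $b=b(a)$. The moments $\E_\pi\|a\|_2^4$ and $\E_\pi\|b(a)\|_2^8$ are at most $\poly(n,e^k)$. By Chebyshev's inequality, with probability at least $1-\theta/3$ the averages $\widehat\E\|a-b\|_2^2$ and $\widehat\E b^{\otimes4}$ are within $1$ of their means, the latter in Hilbert--Schmidt norm. Every $M\in\mathcal M$ has Hilbert--Schmidt norm at most $1$. By \eqref{eq:transport}, the objective is then at most $2L^2+3L^4+2$.

\emph{Step 3: the subspace.} Take the computed solution $b$ and put $e=a-b$. For a small constant $\lambda$, let $V_0$ be spanned by the eigenvectors of $\widehat\E ee^{\mathsf T}$ with eigenvalues above $\lambda^2$ and those of $\widehat\E aa^{\mathsf T}$ with eigenvalues below $\alpha^3/2$. There are at most $Ck/\lambda^2$ of the first kind, by the bound on \eqref{eq:program}. Those of the second kind are orthonormal slopes of thin functions, so there are fewer than $D_0$ of them.

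Let $w\perp V_0$ be a unit vector, and take norms with respect to $\widehat\pi$. Then
\[
\|\ip{e,w}\|_{L_2}\le\lambda,\qquad\|\ip{b,w}\|_{L_4}\le C,\qquad\|\ip{b,w}\|_{L_2}\ge\sqrt{\alpha^3/2}-\lambda .
\]
The first two bounds give the upper estimate. By H\"older's inequality,
\[
\|\ip{b,w}\|_{L_1}\ge\|\ip{b,w}\|_{L_2}^3/\|\ip{b,w}\|_{L_4}^2\ge c,
\]
uniformly in small $\lambda$. Choosing $\lambda\le c/2$ gives the lower estimate.
\end{proof}

The subspace $V_0$ is not yet sufficient, because in \eqref{eq:dec} the two terms may cancel on most of $E$. We remove such cancellations by a determinant-increasing exchange, like the one used for barycentric spanners in \cite{AK}.

\begin{proof}[Proof of Proposition~\ref{prop:sb}]
If $n<D_0$, take $V=\R^n$. Otherwise we maintain $D_0$ thin functions with linearly independent slopes, starting with $\alpha2^{-B}\ip{a,e_j}$ for $j\le D_0$. Let $V$ be the span of $V_0$ and their slopes.

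In each round, compute the list $\mathcal L$ of Lemma~\ref{lem:list} for $V$ and $\widehat\pi$, with $R=\tau^{-1/2}$ and accuracy $\tau$. For each $G'\in\mathcal L$, find a minimizer $w'$ of
\[
\widehat\E\big|[G']_R+\ip{a,w'}\big|\quad\text{subject to}\quad w'\perp V,\ \|w'\|_2\le1,
\]
and form the candidate $5(G'+\ip{\cdot,w'})$, rounded to a fixed polynomial precision. Call a candidate \emph{successful} if it is thin and its slope is at distance at least $2$ from $V$. If none is successful, return $V$. Otherwise, by Lemma~\ref{lem:thin}, one of the maintained functions has its slope at distance less than $1$ from the span of the other slopes. Replace that function by a successful candidate.

Each exchange at least doubles the $D_0$-dimensional volume spanned by the slopes. This volume starts at $(\alpha2^{-B})^{D_0}$ and never exceeds $(C\sqrt n\Lambda)^{D_0}$. So the number of rounds is polynomial, and we may assume that Lemma~\ref{lem:list} succeeds in all of them.

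We claim that the returned subspace satisfies $\widehat\pi\{|F|>\tau\sigma\}>\tau$ for every reduced $F$, where $\sigma=\sigma(F,V)$. Suppose not. Since $|F|\ge1$, we must have $\sigma>1$, and so $\|w\|_2=1$ in \eqref{eq:dec}. By Lemma~\ref{lem:l1l2}, outside a set of $\widehat\pi$-measure $p\le C\tau$ we have $|G+\ip{a,w}|\le\tau$ and $|\ip{a,w}|\le R/2$, and hence $[G]_R=G$. Thus
\[
\widehat\E\big|[G]_R+\ip{a,w}\big|\le\tau+Rp+C\sqrt p\le C\sqrt\tau .
\]
The same bound holds with some $G'\in\mathcal L$ in place of $G$, and then also with the minimizer $w'$ in place of $w$. Subtracting, and using Lemma~\ref{lem:l1l2}, we find $c\|w-w'\|_2\le C\sqrt\tau$. So $\|w'\|_2\ge1/2$ for small $\tau$.

Moreover, outside a set of $\widehat\pi$-measure $C\tau^{1/4}$ we have $|[G']_R+\ip{a,w'}|\le\tau^{1/4}$ and $|\ip{a,w'}|\le R/2$. At these points $|[G']_R|<R$, so $[G']_R=G'$. For small $\tau$ the candidate is therefore thin, and it is successful. This contradiction proves the claim.

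The claim gives \eqref{eq:sb} with $c_0=\tau/2$. The second moment bound holds because $V\supseteq V_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:proper}}

Let $H$ be given by Theorem~\ref{thm:main}, and let $T$ be the set of coordinates it reads. By averaging, we can fix the other coordinates in $f_{x,t}$ so that the resulting halfspace $f$ on $\R^T$ has $d(H,f)\le C\eta$. Let $F$ be a reduced function representing $f$, and put $k=\log(e/\eta)$. Note that $e^k\le em$.

We run the ellipsoid method \cite{GLS} in the space of affine functions on $\R^T$, starting from the ball of radius $2\Lambda$. At a center $Z$, let $E=\{H\ne\sign Z\}$ and estimate $\mu(E)$ to within $\eta$ by sampling. If the estimate is at most $(C_4+1)k^4\eta$, where $C_4$ is a large constant, then $\sign Z$ is the required halfspace. (If $Z$ is constant, use any coordinate vector and a large threshold.) Otherwise $\mu(E)\ge C_4k^4\eta$. In this case we construct a linear functional $\Psi$, of norm at most $2^B\sqrt{n+1}$, such that
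\begin{equation}\label{eq:cut}
\Psi(Z)\le0,\qquad\Psi(F)\ge c_0^2/2 .
\end{equation}
Such cuts preserve a ball of radius $c2^{-B}/\sqrt n$ around $F$. The method must therefore stop after polynomially many steps.

Let $\pi=\mu(\,\cdot\mid E)$, so that $\pi\{H\ne f\}\le C/(C_4k^4)$. Take $V$ from Proposition~\ref{prop:sb}. Add to it the slope of $Z$ and an empirical estimate of $\E_\pi H(a)a$ with error at most $c_0^2/4$. Put $D=\dim V+3\le Ck$. For $a\in E$ define
\[
\Psi_a(Q)=H(a)\,Q(P_Va),\qquad Q\text{ affine}.
\]
These functionals lie in a space of dimension $D-2$, and $\Psi_a(Z)=H(a)Z(a)\le0$. If $H(a)=f(a)$, then in the notation of \eqref{eq:dec},
\[
\Psi_a(F)/\sigma\ge Y(a):=\min\{|F(a)|/\sigma,1\}-H(a)\ip{a,w}.
\]
Proposition~\ref{prop:sb} gives $\E_\pi Y\ge3c_0^2/4$ and $\E_\pi Y^2\le C$. So the average of $\Psi_a$ over $M$ independent samples of $\pi$ violates \eqref{eq:cut} with probability at most $C/M+CM/(C_4k^4)$. Taking $M$ to be a large multiple of $D^2$, and then $C_4$ large, makes this at most $D^{-2}$.

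We reduce this probability by iterated Radon points \cite{CEMST}. Any $D$ points in dimension $D-2$ can be divided into two disjoint groups whose convex hulls meet, and a common point is found by linear algebra. If at most one of the $D$ points violates \eqref{eq:cut}, the common point satisfies it. Apply this operation on a $D$-ary tree with independent averages at the leaves. The failure probabilities at successive heights obey $p_{j+1}\le D^2p_j^2/2$, so $p_j\le2^{-2^j}$.

Height $O(\log\log(mnB))$ thus suffices for a union bound over all steps of the ellipsoid method. The size of the tree, and the growth of the bit lengths along it, are at most $\exp(O(\log D\cdot\log\log(mnB)))$. This is polynomial because $D\le C\log m$. \qed

\section{Conclusion}

With independent sub-gaussian entries, the failure of identifiability observed in \cite{ALPV} does not prevent efficient robust decoding. The sign function of every sparse signal can be recovered in polynomial time, with error linear in the fraction of corrupted bits and, up to logarithms, at the Gaussian sampling rate.

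Two limitations remain. The constant factor is proved only for a branching program, and we do not know whether the factor $\log^4(e/\eta)$ for a single halfspace can be removed. Also, the exponent in the running time and the power of $\log m$ in $\delta$ are large, so the decoder is not a practical one.

\appendix
\section{Remaining proofs}

\subsection{Proof of Lemma~\ref{lem:unif}}

(a) Halfspaces with $s_1$-sparse normals induce at most $(mn)^{Cs_1}$ subsets of any $2m$ points. There are at most $(J+5)^{2(J+3)}$ ways to connect the nodes of a program. So the sets in question induce at most $e^{C\Delta}$ subsets. The relative deviation inequalities of Vapnik and Chervonenkis \cite[Theorem 5.1]{BBL} then give
\[
\big|\#\{i:a_i\in S\}-m\mu(S)\big|\le C\big(\sqrt{m\mu(S)\Delta}+\Delta\big)
\]
for all such $S$, with probability at least $1-1/2m$. This implies (a).

(b) Fix $I$, a set $T$ of at most $s_1$ coordinates, and a $|T|\times\ell$ matrix $U$ of operator norm at most $1$. Let $A$ be the matrix with rows $a_i$, $i\in I$, restricted to $T$. The linear map $A\mapsto AU$ has operator norm at most $1$ and Hilbert--Schmidt norm at most $\sqrt{|I|\ell}$. By \cite[Theorem 2.1]{RV},
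\[
P\big(\|AU\|_{HS}>C\sqrt{|I|\ell}+u\big)\le2e^{-cu^2}.
\]
The matrices $U$ have a $\frac12$-net in operator norm of size $5^{s_1\ell}$, and passing to the net costs a factor of $2$. There are at most $(n+1)^{s_1}$ sets $T$, and at most $m^j$ sets $I$ of size $j$. Since $j\ge\Delta\ge s_1\log(mn)$, a union bound with $u^2=Cj\ell$, summed over $j$, proves (b). \qed

\subsection{Corrupted measurement vectors: Proof of Theorem~\ref{thm:nasty}}

Run the algorithm of Section~\ref{sec:main} on the observed pairs, with $T=T'=[n]$ throughout. Now let $b(E)$ count the replaced indices whose original or new vector lies in $E$. Over disjoint regions these counts add up to at most $2\beta m$. The proof of Theorem~\ref{thm:main} therefore goes through once we establish Proposition~\ref{prop:split} in this setting. We abort any call that exceeds its polynomial time bound, and stop at that region.

Assume that $b(E)\le\rho\min(m_+,m_-)$. Then \eqref{eq:compare} holds as before, and it gives $\mu(E)\ge1/m$. Lemma~\ref{lem:screen} is trivial, with $W=\{F>0\}$. The only missing ingredient is the eigenvalue bound for $\nu_\pm$.

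Among the probability measures $\nu'_\pm\le\nu_\pm/(1-\rho)$, choose those that minimize the sum of the $\min(\ell,n)$ largest eigenvalues of $\E_{\nu'_\pm}aa^{\mathsf T}$. This is a convex program. The uniform measure on the unreplaced indices in $I_\pm$ is feasible, so by Lemma~\ref{lem:unif}(b) the minimum is at most $C_0\ell$. Also $\nu'_\pm$ is within $\rho$ of $\nu_\pm$ in total variation, so it satisfies the second bound in \eqref{eq:compare}.

The argument of Section~\ref{sec:sep}, applied to $\nu'_\pm$, finds a halfspace satisfying \eqref{eq:twogamma} for these measures. For $\rho\le\gamma/2$, it satisfies \eqref{eq:adv} for $\nu_\pm$. \qed

\end{document}
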